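\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Analytic hypoellipticity and non-symplectic strata]
{Analytic Hypoellipticity in the Presence\\ of Non-Symplectic Strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge5$ we exhibit a sum of squares of real polynomial vector fields, of step two, which is analytic hypoelliptic although its Poisson stratification contains a non-symplectic stratum. In fact its characteristic variety has no stratification by symplectic manifolds. This disproves the necessity part of the Treves conjecture. We also show that an analytic hypoelliptic sum of squares need not be microlocally analytic hypoelliptic.

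The proofs rest on a conservation law for analytic singularities. An operator with double characteristics whose characteristic manifold is foliated by Treves curves is treated in the same way.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sum of squares $P=X_1^2+\dots+X_r^2$ of real analytic vector fields satisfying the bracket condition is $C^\infty$ hypoelliptic \cite{Ho67}, but it need not be analytic hypoelliptic \cite{BG}. We use the latter term in its standard sense: for every open set $U$, a distribution $u$ in $U$ is analytic if $Pu$ is.

The basic positive results, due to Treves \cite{Tr78}, Tartakoff \cite{Ta}, M\'etivier \cite{Me} and Sj\"ostrand \cite{Sj83}, assume that the characteristic set is a symplectic manifold. Albano, Bove and Tartakoff \cite{ABT} allow the lower order terms to make the lowest eigenvalue vanish on a second manifold. They require this one to be symplectic too, and regard both requirements as essential.

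Treves turned this experience into a conjecture \cite{Tr99,Tr06}, see also \cite{BT}. He divides the characteristic variety of $P$ into analytic manifolds, the Poisson strata, on each of which the rank of the symplectic form and the length of the first non-vanishing bracket are constant. The conjecture says that $P$ is analytic hypoelliptic if and only if all these strata are symplectic.

Albano, Bove and Mughetti \cite{ABM}, and then Bove and Mughetti \cite{BM17}, showed that the condition is not sufficient. Its necessity is explicitly left open in \cite{ABM}, and as far as we know it has stayed open; see \cite{BM20} for a survey. It is supported by the classical examples, in which a singularity is carried by a Hamilton leaf, that is, by a leaf of the null foliation of a stratum. The leaf is transverse to the cotangent fibres in the example of Baouendi and Goulaouic, and is a ray in that of M\'etivier \cite{Me2}.

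Compact leaves are known to be compatible with weaker kinds of regularity. This is the case for global regularity on tori, see Cordaro and Himonas \cite{CH} and the discussion in \cite{Tr06}. It is also the case for regularity of germs, see Hanges \cite{Ha} and Bove, Derridj and Tartakoff \cite{BDT}. These operators are not analytic hypoelliptic in the standard sense, since a small open set contains only a piece of a leaf.

In this paper we prove that the necessity part of the conjecture is false. Our operator has a three-dimensional stratum whose Hamilton leaves are circles, \emph{each contained in a single cotangent fibre}. No open subset of the base can cut such a leaf. The closest precedent is the operator of Hanges, for which the leaves over the origin are of this kind while the neighbouring ones are not. The geometric difficulty is that symbols of vector fields are linear on the fibres, so the fibres of the characteristic variety are linear spaces. We obtain the required round cone as the intersection of two components. The stratum is therefore the singular locus of the variety, and is not an artefact of a particular way of stratifying it.

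The regularity we obtain depends on the whole circle. For a closely related operator we prove that singularities do run along arcs of it. Thus analytic hypoellipticity of a sum of squares does not imply microlocal analytic hypoellipticity; we know of no earlier example of this. The microlocal version of the necessity statement is therefore a separate question, and we do not settle it.

The Treves--Tartakoff theorem confines the singularities to the non-symplectic stratum, and it remains to prevent them from passing from one circle to another. For this we use a translation and a dilation which preserve the module spanned by the vector fields. We show that the symbols of their generators are conserved quantities for analytic singularities. The idea of exploiting flows that respect the characteristic geometry comes from Sj\"ostrand \cite{Sj83} and Grigis and Sj\"ostrand \cite{GS}. Here the flows are not required to separate the points of the stratum, but only their projections to the base.

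\section{Statement of the results}\label{s:st}

Let $(x,y,t)\in\R^2\times\R^2\times\R$, with dual variables $(\xi,\eta,\tau)$, and set
\begin{equation}\label{eq:X}
\begin{aligned}
X_1&=\partial_{x_1}-x_2\partial_t, &
X_2&=\partial_{x_2}+x_1\partial_t,\\
X_3&=x_1(\partial_t+\partial_{y_1})+x_2\partial_{y_2},\quad &
X_4&=x_1\partial_{y_2}+x_2(\partial_t-\partial_{y_1}),\\
X_5&=(x_1y_1-x_2y_2)\partial_t, &
X_6&=(x_1y_2+x_2y_1)\partial_t .
\end{aligned}
\end{equation}
In dimension $n>5$ we add variables $z\in\R^{n-5}$, with dual variables $z^*$, and the fields
\begin{equation}\label{eq:Z}
\partial_{z_l},\qquad z_l\partial_{y_1},\qquad z_l\partial_{y_2},\qquad z_l\partial_t,\qquad 1\le l\le n-5 .
\end{equation}
Denote the complete list by $X_1,\dots,X_r$ and put $P=\sum X_j^2$. Since
\[
[X_1,X_2]=2\partial_t,\qquad [X_1,X_3]=\partial_t+\partial_{y_1},\qquad [X_2,X_3]=\partial_{y_2},
\]
the bracket condition holds everywhere at step two.

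By a \emph{stratification} of $\Char P\subset T^*\R^n\setminus0$ we mean a locally finite partition into connected analytic submanifolds, such that the closure of each stratum is a union of strata. Our main result is the following.

\begin{theorem}\label{t:1}
Let $n\ge5$.
\begin{itemize}
\item[(i)] $P$ is analytic hypoelliptic in $\R^n$. So is every operator
\begin{equation}\label{eq:gen}
\sum_{j,k=1}^r g_{jk}X_jX_k+\sum_{j=1}^r g_jX_j+g_0
\end{equation}
with real valued analytic coefficients and $(g_{jk})$ symmetric and positive definite.
\item[(ii)] The Poisson stratification of $\Char P$ has a stratum of dimension three, which is therefore not symplectic. The same is true of every stratification of $\Char P$.
\end{itemize}
\end{theorem}

The second result concerns the following sum of squares in $\R^5$:
\begin{equation}\label{eq:R}
R=\partial_{x_1}^2+\partial_{x_2}^2+X_3^2+X_4^2+X_5^2+X_6^2+(|x|^2\partial_t)^2 .
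\end{equation}

\begin{theorem}\label{t:2}
$R$ is analytic hypoelliptic in $\R^5$, but there is $u\in L^2(\R^5)$ with $WF_a(u)\neq WF_a(Ru)$.
\end{theorem}

Both regularity statements come from a general criterion. Let $Q_0=\mathrm{Id}$, let $Q_1,\dots,Q_r$ be differential operators with analytic coefficients in an open set $\Omega\subset\R^n$, and let
\begin{equation}\label{eq:L}
L=\sum_{j,k=0}^r Q_j^*\,a_{jk}\,Q_k,
\end{equation}
where the $a_{jk}$ are analytic functions. We write $(p,\zeta)$ for a point of $T^*\Omega$ and make three assumptions.

\begin{itemize}
\item[$(H1)$] $L$ is $C^\infty$ hypoelliptic, and each point of $\Omega$ has a neighborhood $U$ such that
\[
\sum_{j=0}^r\|Q_jv\|^2\le C\,|(Lv,v)|,\qquad v\in C_0^\infty(U).
\]
\item[$(H2)$] There are real vector fields $V_1,\dots,V_d$ with analytic coefficients such that
$[V_l,Q_j]=\sum_{k=0}^r c_{ljk}Q_k$, with $c_{ljk}$ analytic.
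\end{itemize}
The symbols of these fields define a map
\[
\mu(p,\zeta)=\bigl(\zeta\cdot V_1(p),\dots,\zeta\cdot V_d(p)\bigr)\in\R^d .
\]
\begin{itemize}
\item[$(H3)$] There is a closed conic set $B\subset T^*\Omega\setminus0$ such that
\[
WF_a(u)\subset WF_a(Lu)\cup B
\]
for every distribution $u$ in an open subset of $\Omega$. The map $\mu$ does not vanish on $B$, and two points of $B$ with the same image under $\mu$ lie in the same cotangent fibre.
\end{itemize}

\begin{theorem}\label{t:3}
If $(H1)$, $(H2)$ and $(H3)$ hold, then $L$ is analytic hypoelliptic in $\Omega$.
\end{theorem}

The fields $V_l$ need not commute with $L$ or with each other.

\begin{example}
In $\R^2_x\times\R_t$ take $Q_1=\partial_{x_1}-x_2|x|^2\partial_t$, $Q_2=\partial_{x_2}+x_1|x|^2\partial_t$ and $L=Q_1^*Q_1+Q_2^*Q_2$. The assumptions hold with $V_1=\partial_t$, $V_2=x\cdot\partial_x+4t\partial_t$ and $B=\{x=\xi=0\}$. We recover a known case of \cite{GS}. Here $B$ is symplectic and $\mu$ is injective on it. In Theorems \ref{t:1} and \ref{t:2} the level sets of $\mu$ in $B$ will be circles.
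\end{example}

\section{The characteristic variety}\label{s:char}

In this section we describe $\Char P$, prove part (ii) of Theorem \ref{t:1}, and locate the possible analytic singularities. We identify $x,y,\xi,\eta$ with complex numbers, and a vector field with its real symbol. Then
\begin{equation}\label{eq:symb}
X_1+iX_2=\xi+i\tau x,\qquad X_3+iX_4=\tau x+\eta\bar x,\qquad X_5+iX_6=\tau xy .
\end{equation}
On $\Char P$ we have $(\eta,\tau)\ne0$, since otherwise the whole covector vanishes. Hence the fields \eqref{eq:Z} merely impose the equations $z=z^*=0$, and they raise the rank of the differential of $X=(X_1,\dots,X_r)$ by $2(n-5)$. \emph{In this section the equations $z=z^*=0$ are understood, and ranks are given for $n=5$.}

Define three closed subsets of $T^*\R^n\setminus0$ by
\begin{align*}
\Sigma_1&=\{x=\xi=0\},\\
\Sigma_2&=\{y=0,\ \ \xi+i\tau x=0,\ \ \tau x+\eta\bar x=0,\ \ |\eta|^2=\tau^2\},\\
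S&=\Sigma_1\cap\Sigma_2=\{x=y=\xi=0,\ \ |\eta|=|\tau|\ne0\}.
\end{align*}
The set $S$ is a manifold of dimension three, with coordinates $t$, $\tau$ and $\arg\eta$. The symplectic form $\sigma$ restricts to $d\tau\wedge dt$ on $S$. The Hamilton leaves are thus the circles on which $t$ and $\tau$ are constant, and each of them lies in one fibre.

\begin{lemma}\label{l:geo}
We have $\Char P=\Sigma_1\cup\Sigma_2$. Moreover:
\begin{itemize}
\item[(a)] $\Sigma_1$ is a symplectic manifold of codimension $4$.
\item[(b)] $\Sigma_2$ is a manifold of codimension $6$, and the restriction of $\sigma$ to it degenerates exactly on $S$.
\item[(c)] $dX$ has rank $6$ on $\Sigma_2\setminus S$, rank $4$ on $\Sigma_1\setminus S$, and rank $3$ on $S$.
\end{itemize}
\end{lemma}

\begin{proof}
The characteristic points with $x=0$ form $\Sigma_1$. At a characteristic point with $x\ne0$, the second expression in \eqref{eq:symb} gives $|\eta|=|\tau|$. Hence $\tau\neq0$, and the third gives $y=0$. This proves the first assertion, and (a) is clear.

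The set $\Sigma_2$ is parametrized by $t$, $\tau\ne0$ and $(s,\varphi)\in\R^2$ through
\[
x=se^{i\varphi},\qquad y=0,\qquad \xi=-i\tau x,\qquad \eta=-\tau e^{2i\varphi}.
\]
This is an embedding once $(s,\varphi)$ is identified with $(-s,\varphi+\pi)$, and $S$ corresponds to $s=0$. The canonical one-form restricts to $\tau(dt-s^2d\varphi)$. Its differential is
\[
d\tau\wedge(dt-s^2d\varphi)-2\tau s\,ds\wedge d\varphi,
\]
which degenerates exactly when $s=0$. This is (b).

On $\Sigma_2\setminus S$ the differential of \eqref{eq:symb} with respect to $(\xi,\eta,y)$ is multiplication by $(1,\bar x,\tau x)$, which is invertible. On $\Sigma_1$ the differential of \eqref{eq:symb} is
\[
(\delta x,\delta\xi)\longmapsto
\bigl(\delta\xi+i\tau\,\delta x,\ \ \tau\,\delta x+\eta\,\overline{\delta x},\ \ \tau y\,\delta x\bigr).
\]
The second component is injective in $\delta x$ unless $|\eta|=|\tau|$. In that case it has rank one and $\tau\ne0$, so the third component is injective unless $y=0$. This proves (c).
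\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1} (ii)]
It suffices to show that $S$ is a union of strata. There are only countably many strata, so one of them then has dimension three.

In the first stage of Treves' construction \cite{Tr06,BT} the variety is split according to the rank of the differential of its equations. The regular points of maximal rank are set aside, the minors of that order are appended to the equations, and the procedure is repeated. The later stages only subdivide the pieces so obtained. By Lemma \ref{l:geo} the first step sets aside $\Sigma_2\setminus S$. The minors of order six have zero differential on $\Sigma_1$, where the rank is at most four. The second step therefore sets aside $\Sigma_1\setminus S$, and what is left is $S$.

Now take any stratification, and let $j=1$ or $2$. The set $\Sigma_j\setminus S$ is open in $\Char P$. A stratum which meets it does so in a relatively open set. The polynomials defining $\Sigma_j$ then vanish on the whole stratum, by analytic continuation. Since $\Sigma_j\setminus S$ is dense in $\Sigma_j$ and the partition is locally finite, $\Sigma_j$ is the union of the closures of these strata. Thus $\Sigma_1$ and $\Sigma_2$ are unions of strata, and so is their intersection $S$.
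\end{proof}

\begin{remark}
The set $S$ is the singular locus of $\Char P$. It is also the set where $dX$ has least rank, and the set where $\sigma$ degenerates on the component $\Sigma_2$. The two symplectic manifolds $\Sigma_1$ and $\Sigma_2\setminus S$ do partition $\Char P$. That partition is neither a stratification nor the one defined by Treves.
\end{remark}

We shall use the Treves--Tartakoff theorem in its microlocal form \cite{Tr78,Me,Sj83}. Let $L$ be an analytic differential operator whose principal symbol is nonnegative and vanishes, near $\rho$, exactly to second order on a symplectic analytic manifold. Suppose that $\rho$ lies on this manifold and that the subprincipal symbol vanishes at $\rho$. (The localized operator is then a positive harmonic oscillator, hence injective.) The theorem states that $\rho\notin WF_a(Lu)$ implies $\rho\notin WF_a(u)$.

\begin{proposition}\label{p:off}
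Let $L$ be either an operator of the form \eqref{eq:gen} or the operator $R$. Then $WF_a(u)\subset WF_a(Lu)\cup S$ for every distribution $u$.
\end{proposition}

\begin{proof}
Consider \eqref{eq:gen}. Off $\Char P$ we use elliptic regularity. Near a point of $\Char P\setminus S$ the characteristic set is a symplectic manifold whose codimension equals the rank of $dX$, by Lemma \ref{l:geo}. The principal symbol $\sum g_{jk}X_jX_k$ of $-L$ therefore vanishes there exactly to second order. As $(g_{jk})$ is symmetric, the subprincipal symbol is a linear combination of the $X_j$ and vanishes on $\Char P$. So the theorem just quoted applies.

The characteristic set of $R$ is given by
\[
\xi=0,\qquad \tau x+\eta\bar x=0,\qquad \tau xy=0,\qquad \tau|x|^2=0 .
\]
If $x\ne0$ these equations force $\tau=0$ and then $\eta=0$. Hence $\Char R=\Sigma_1$. The computation in Lemma \ref{l:geo} (c) shows that the differential of the equations has rank four on $\Sigma_1\setminus S$, and we conclude as before.
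\end{proof}

\section{The conjugated operators}\label{s:conj}

In this section $L$ is given by \eqref{eq:L} and satisfies $(H1)$ and $(H2)$. We transport $L$ along the flows of the $V_l$, and show that the inverse of the resulting family depends holomorphically on the flow parameters.

\subsection{Cut-off functions}

A sequence $\psi_N$, $N\ge1$, of smooth functions supported in a fixed compact set will be called \emph{admissible} if for each $\alpha$ there is $C_\alpha$ such that
\[
|\partial^{\alpha+\gamma}\psi_N|\le C_\alpha(C_\alpha N)^{|\gamma|},\qquad |\gamma|\le N .
\]
There are admissible sequences equal to $1$ near a given compact set and supported in a given neighborhood of it. Admissibility is preserved by products, differentiation, multiplication by analytic functions and analytic changes of variables.

We recall three facts from \cite{Ho1} (Definition 8.4.3, Lemma 8.4.4 and Theorem 8.5.1).
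\begin{itemize}
\item[(A)] $(p_0,\zeta_0)\notin WF_a(u)$ if and only if there is a bounded sequence $u_N$ in $\mathcal E'$, equal to $u$ in a fixed neighborhood of $p_0$, such that
\begin{equation}\label{eq:wf}
|\hat u_N(\zeta)|\le C(CN/|\zeta|)^N
\end{equation}
in a fixed conic neighborhood of $\zeta_0$.
\item[(B)] Let $K$ be compact and $F$ a closed cone with $WF_a(u)\cap(K\times F)=\emptyset$. If $\psi_N$ is admissible and supported in $K$, then $u_N=\psi_Nu$ satisfies \eqref{eq:wf} in $F$.
\item[(C)] If $\Psi$ is an analytic map none of whose conormal covectors belongs to $WF_a(u)$, then $WF_a(u\circ\Psi)\subset\Psi^*WF_a(u)$.
\end{itemize}

\subsection{The holomorphic family}

Fix $p_0\in\Omega$ and concentric balls $\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset U$ with center $p_0$, where $U$ is as in $(H1)$. For small $b\in\R^d$ put
\[
\Phi_b=\exp(b_1V_1)\circ\dots\circ\exp(b_dV_d),\qquad J_b=\det d\Phi_b .
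\]

\begin{lemma}\label{l:G}
There is a family $G(b)$ of bounded operators in $L^2(\Omega_3)$, holomorphic near $0\in\C^d$, such that
\begin{equation}\label{eq:G}
v\circ\Phi_b=G(b)\bigl[J_b\cdot(Lv)\circ\Phi_b\bigr]
\end{equation}
for all $v\in C_0^\infty(\Omega_2)$ and all real $b$ in a neighborhood of $0$ independent of $v$.
\end{lemma}

\begin{proof}
Let $T_sv=v\circ\exp(sV_l)$ and $Q_j(s)=T_sQ_jT_s^{-1}$. By $(H2)$,
\[
\frac{d}{ds}Q_j(s)=\sum_k\bigl(c_{ljk}\circ\exp(sV_l)\bigr)\,Q_k(s).
\]
At each point $p$ this is a linear system of ordinary differential equations for the coefficients of the $Q_j(s)$. Its fundamental matrix is analytic in $(s,p)$. Applying this to each flow in turn we find
\begin{equation}\label{eq:e}
\bigl(Q_j(v\circ\Phi_b^{-1})\bigr)\circ\Phi_b=\sum_k e_{jk}(b,p)\,Q_kv,
\end{equation}
where the $e_{jk}$ are analytic near $\{0\}\times\overline{\Omega}_3$ and $e_{jk}(0,p)=\delta_{jk}$.

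For $v,w\in C_0^\infty(\Omega_3)$ define
\[
\mathfrak a_b(v,w)=\bigl(L(v\circ\Phi_b^{-1}),\,w\circ\Phi_b^{-1}\bigr).
\]
Move the $Q_j^*$ to the right, change variables and use \eqref{eq:e}. This gives
\[
\mathfrak a_b(v,w)=\sum_{j,k}\int \tilde a_{jk}(b,p)\,Q_kv\,\overline{Q_jw}\,dp,
\]
with $\tilde a_{jk}$ analytic near $\{0\}\times\overline{\Omega}_3$.

Let $\mathcal H\subset L^2(\Omega_3)$ be the completion of $C_0^\infty(\Omega_3)$ in the norm $(\sum_{j=0}^r\|Q_jv\|^2)^{1/2}$. The last formula defines bounded operators $A(b)$ from $\mathcal H$ to its antidual, and they depend holomorphically on $b$ near $0\in\C^d$. By $(H1)$ and the Lax--Milgram lemma, $A(0)$ is invertible. Hence $A(b)^{-1}$ exists and is holomorphic near $0$. Let $G(b)$ be its restriction to $L^2(\Omega_3)$.

If $v\in C_0^\infty(\Omega_2)$ and $b$ is real and small, then $v\circ\Phi_b\in C_0^\infty(\Omega_3)$ and
\[
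\mathfrak a_b(v\circ\Phi_b,w)=(Lv,\,w\circ\Phi_b^{-1})=\bigl(J_b\cdot(Lv)\circ\Phi_b,\,w\bigr).
\]
This is \eqref{eq:G}.
\end{proof}

\subsection{Estimates in the flow parameters}

Fix $\delta_0>0$ such that $G$ is holomorphic near the real ball $|b|\le2\delta_0$ and \eqref{eq:G} holds in that ball. For an $L^2(\Omega_3)$-valued function $F(b)$ we denote by $\mathcal FF(\beta)$ its Fourier transform in $b$.

\begin{lemma}\label{l:mult}
Let $F_N$ be uniformly bounded continuous $L^2(\Omega_3)$-valued functions supported in $|b|\le\delta_0$. Let $\beta_0\ne0$, and suppose that
\begin{equation}\label{eq:dec}
\|\mathcal FF_N(\beta)\|\le C(CN)^N|\beta|^{n-N},\qquad N>n,
\end{equation}
for $|\beta|\ge1$ in a conic neighborhood $\Gamma$ of $\beta_0$. Then $GF_N$ satisfies \eqref{eq:dec}, with another constant, for $|\beta|\ge2$ in a smaller conic neighborhood $\Gamma'$ of $\beta_0$.
\end{lemma}

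\begin{proof}
Let $\psi_N$ be admissible, equal to $1$ for $|b|\le\delta_0$ and supported in $|b|\le2\delta_0$, and put $G_N=\psi_NG$. By Cauchy's inequalities $G_N$ is admissible in the operator norm. Integration by parts then gives
\[
\|\mathcal FG_N(\gamma)\|\le C(1+|\gamma|)^{-d-1}\min\bigl\{1,(CN/|\gamma|)^N\bigr\}.
\]
Since $GF_N=G_NF_N$, we have
\[
\mathcal F(GF_N)(\beta)=(2\pi)^{-d}\int\mathcal FG_N(\gamma)\,\mathcal FF_N(\beta-\gamma)\,d\gamma .
\]
Choose $\Gamma'$ and $0<c\le1/2$ so that $\beta-\gamma\in\Gamma$ whenever $\beta\in\Gamma'$ and $|\gamma|\le c|\beta|$. In the region $|\gamma|\le c|\beta|$ we use \eqref{eq:dec} and the uniform integrability of $\mathcal FG_N$. In the rest of the integral $\mathcal FF_N$ is uniformly bounded, and the contribution is at most $C(CN/(c|\beta|))^N$.
\end{proof}

\section{Proof of Theorem \ref{t:3}}

Let $Lu=f$ be analytic near $p_0$. We choose the balls of Section \ref{s:conj} so that $u$ is defined and $f$ is analytic near $\overline\Omega_3$. There $u$ is smooth by $(H1)$, and $WF_a(u)\subset B$ by $(H3)$. Take $(p_0,\zeta_0)\in B$ and set $\beta_0=\mu(p_0,\zeta_0)\neq0$. We must show that $(p_0,\zeta_0)\notin WF_a(u)$.

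\medskip\noindent{\bf Step 1: lifting.}
For a function $v$ write $\tilde v(b,p)=v(\Phi_b(p))$, and let $\beta$ be the variable dual to $b$. The map $(b,p)\mapsto\Phi_b(p)$ is a submersion. By (C), every point of $WF_a(\tilde v)$ has the form
\begin{equation}\label{eq:lift}
\bigl(b,p;\ {}^t\partial_b\Phi_b(p)\,\zeta,\ {}^t\partial_p\Phi_b(p)\,\zeta\bigr),
\qquad (\Phi_b(p),\zeta)\in WF_a(v).
\end{equation}
At $b=0$ the covector in \eqref{eq:lift} is $(\mu(p,\zeta),\zeta)$, with $\zeta\ne0$. We may therefore apply (C) again to the restriction $u=\tilde u|_{b=0}$. This shows that it is enough to prove
\begin{equation}\label{eq:goal}
(0,p_0;\beta_0,\zeta_0)\notin WF_a(\tilde u).
\end{equation}

Let $K=\overline\Omega_2\setminus\Omega_1$, and consider the compact set
\[
\{\mu(p,\zeta):\ (p,\zeta)\in B,\ p\in K,\ |\zeta|=1\}.
\]
By $(H3)$ and homogeneity it contains neither $0$ nor a positive multiple of $\beta_0$. Hence it is disjoint from some closed cone $\Gamma\ni0$ which has $\beta_0$ in its interior. By continuity there is $\delta\in(0,\delta_0]$ such that ${}^t\partial_b\Phi_b(p)\,\zeta\notin\Gamma$ whenever $(\Phi_b(p),\zeta)\in B$ and $(b,p)$ belongs to
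\[
\tilde K=\{(b,p):\ |b|\le\delta,\ \Phi_b(p)\in K\}.
\]
Since $WF_a(\partial^\alpha u)\subset B$, it follows from \eqref{eq:lift} that, for every $\alpha$,
\begin{equation}\label{eq:miss}
WF_a\bigl(\widetilde{\partial^\alpha u}\bigr)\cap\bigl(\tilde K\times(\Gamma\times\R^n)\bigr)=\emptyset .
\end{equation}

\medskip\noindent{\bf Step 2: the right hand side.}
Let $\chi_N\in C_0^\infty(\Omega_2)$ be admissible and equal to $1$ near $\overline\Omega_1$. Let $\phi_N(b)$ be admissible, supported in $|b|\le\delta$ and equal to $1$ for $|b|\le\delta/2$. Then
\[
L(\chi_Nu)=\chi_Nf+\sum_\alpha h_{N,\alpha}\,\partial^\alpha u,
\]
where the sum is finite and the $h_{N,\alpha}$ are admissible and supported in $K$. Put
\[
F_N(b,p)=\phi_N(b)\,J_b(p)\,\bigl(L(\chi_Nu)\bigr)(\Phi_b(p)).
\]
These functions are uniformly bounded. Each $F_N$ is the sum of an admissible sequence times the analytic function $\tilde f$, and of admissible sequences supported in $\tilde K$ times the functions $\widetilde{\partial^\alpha u}$. By (B) and \eqref{eq:miss}, the Fourier transform of $F_N$ in all the variables satisfies
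\[
|\hat F_N(\beta,\zeta)|\le C(CN)^N\bigl(|\beta|^2+|\zeta|^2\bigr)^{-N/2},
\qquad \beta\in\Gamma,\quad\zeta\in\R^n .
\]
Integrating the square over $\zeta$ and using Plancherel's theorem, we obtain \eqref{eq:dec} in $\Gamma$.

\medskip\noindent{\bf Step 3: conclusion.}
Let $W_N(b,p)=\phi_N(b)\,(\chi_Nu)(\Phi_b(p))$. Lemma \ref{l:G} says that $W_N=GF_N$. By Lemma \ref{l:mult}, $W_N$ satisfies \eqref{eq:dec} for $\beta\in\Gamma'$, $|\beta|\ge2$. As $\Omega_3$ is bounded, the Cauchy--Schwarz inequality gives
\[
|\hat W_{N+n}(\beta,\zeta)|\le C(CN/|\beta|)^N,
\qquad \beta\in\Gamma',\quad |\beta|\ge2,\quad \zeta\in\R^n .
\]
In a small conic neighborhood of $(\beta_0,\zeta_0)$ we have $\beta\in\Gamma'$ and $|\zeta|\le C|\beta|$. So \eqref{eq:wf} holds there for the sequence $W_{N+n}$; for bounded frequencies it is trivial. The $W_N$ are uniformly bounded, have support in a fixed compact set, and equal $\tilde u$ in a fixed neighborhood of $(0,p_0)$. Hence (A) yields \eqref{eq:goal}. \qed

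\section{Proof of Theorem \ref{t:1}}\label{s:p1}

Part (ii) was proved in Section \ref{s:char}. For part (i), let $-L$ be an operator of the form \eqref{eq:gen}. The fields $X_j$ are divergence free, so $X_j^*=-X_j$, and $L$ has the form \eqref{eq:L} with $Q_j=X_j$. We check the three assumptions.

The operator $L$ is hypoelliptic by H\"ormander's theorem \cite{Ho67}, applied after taking a square root of $(g_{jk})$. Integration by parts gives, locally,
\[
\re(Lv,v)\ge c\sum_{j=1}^r\|X_jv\|^2-C\|v\|^2 .
\]
Suppose that $|x_1-x_1^0|\le\varepsilon$ on the support of $v$. Since $X_1x_1=1$,
\[
\|v\|^2=-2\re\int(x_1-x_1^0)\,(X_1v)\,\bar v\le2\varepsilon\|X_1v\|\,\|v\| .
\]
For small $\varepsilon$ the two inequalities give $(H1)$.

Next take
\[
V_1=\partial_t,\qquad
V_2=x\cdot\partial_x+z\cdot\partial_z+2y\cdot\partial_y+2t\,\partial_t .
\]
The field $V_1$ commutes with every $X_j$. We have $[V_2,X_j]=X_j$ for $j=5,6$, and $[V_2,X_j]=-X_j$ for all other $j$. Thus $(H2)$ holds.

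By Proposition \ref{p:off} we may take $B=S$. On $S$ we have $x=y=z=0$ and $\tau\ne0$, and therefore
\[
\mu=(\tau,\,2t\tau).
\]
This vector is nonzero. It determines $t$, and with it the base point. So $(H3)$ holds, and Theorem \ref{t:3} shows that $L$ is analytic hypoelliptic. \qed

\section{Proof of Theorem \ref{t:2}}

The fields in \eqref{eq:R} satisfy the bracket condition, since the brackets $[\partial_{x_j},X_k]$, $k=3,4$, span $\partial_{y_1},\partial_{y_2},\partial_t$. They commute with $V_1$, and each is an eigenvector of $[V_2,\cdot\,]$. The argument of Section \ref{s:p1} therefore applies without change, and $R$ is analytic hypoelliptic.

We now construct $u$. Take the Fourier transform in $(y,t)$ and put $\eta=\tau\theta$. Then $-R$ becomes the operator
\[
H_\tau=-\Delta_x-|x|^2\Delta_\theta+\tau^2W(x,\theta),\qquad
W=|x+\theta\bar x|^2+|x|^4,
\]
acting in the variables $(x,\theta)\in\C^2=\R^4$. For $\tau\ge1$ we realize $H_\tau$ by closing its quadratic form on $C_0^\infty(\R^4)$. We have $H_\tau\ge-\Delta_x+|x|^4\ge c>0$. The form is a Dirichlet form, so $H_\tau^{-1}$ preserves positivity.

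Fix $\phi\in C_0^\infty(\R^4)$ with $\phi\ge0$, supported in $|\theta+1|\le1/2$, and equal to $1$ where $|x|\le1/2$ and $|\theta+1|\le1/4$. Put $f_\tau=H_\tau^{-1}\phi$. Then $f_\tau\ge0$, the map $\tau\mapsto f_\tau$ is bounded and continuous with values in $L^2$, and $f_\tau$ is smooth where $x\ne0$. The next lemma shows that the decay of $f_\tau$ along the circle $|\theta|=1$ is slower than any exponential.

\begin{lemma}\label{l:low}
Let $0<s\le1/4$. For $\tau$ large, depending on $s$, we have
\[
f_\tau(x,\theta)\ge c\,\tau^{-2}e^{-116\,s\tau}
\qquad\text{if}\quad |x-is|^2+s^{-2}|\theta-1|^2\le(\tau s^2)^{-2}.
\]
\end{lemma}

\begin{proof}
Choose $\psi\in C_0^\infty(\R^4)$, supported where $\phi=1$, and equal to $1$ where $|x|\le1/3$ and $|\theta+1|\le1/8$. Then $H_\tau\psi\le C\tau^2\phi$, so that
\begin{equation}\label{eq:start}
f_\tau\ge c\,\tau^{-2}\psi .
\end{equation}

Consider the arc $x=se^{i\varphi}$, $\theta=-e^{2i\varphi}$, $0\le\varphi\le\pi/2$. It joins $(s,-1)$ to $(is,1)$, and on it $W=s^4$. We measure distances in the coordinates $(x,\theta/s)$, in which the arc has length at most $4/s$. Put $h=(\tau s^2)^{-1}$. For large $\tau$, within distance $3h$ of the arc we have
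\[
1/2\le|x|^2/s^2\le2,\qquad h^2\tau^2W\le2 .
\]
Take a ball of radius $3h$ centered on the arc and rescale it to the ball $|Z|\le3$, $Z=(Z',Z'')\in\R^2\times\R^2$. The operator $h^2H_\tau$ becomes
\[
M=-\Delta_{Z'}-a\Delta_{Z''}+w,\qquad 1/2\le a\le2,\quad 0\le w\le2,
\]
and $Mf_\tau\ge0$. The function $g=e^{-7|Z|^2}-e^{-63}$ vanishes for $|Z|=3$ and satisfies
\[
Mg\le\bigl(86-98|Z|^2\bigr)e^{-7|Z|^2}\le0\qquad\text{for}\quad 1\le|Z|\le3 .
\]
If $f_\tau\ge m$ for $|Z|\le1$, the maximum principle gives $f_\tau\ge mg$ for $1\le|Z|\le3$. Hence $f_\tau\ge e^{-29}m$ for $|Z|\le2$.

A lower bound on a ball of radius $h$ thus passes, with the loss of a factor $e^{-29}$, to the ball obtained by moving the center a distance at most $h$ along the arc. We start from \eqref{eq:start} at $(s,-1)$ and reach $(is,1)$ in at most $4/(sh)+1=4s\tau+1$ steps.
\end{proof}

Define $u$ by its Fourier transform in $(y,t)$:
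\[
\hat u(x,\eta,\tau)=\tau^{-3}f_\tau(x,\eta/\tau)\quad\text{for }\tau\ge1,
\qquad \hat u=0\quad\text{for }\tau<1 .
\]
Then $u\in L^2(\R^5)$. The corresponding transform of $-Ru$ is $\tau^{-3}\phi(x,\eta/\tau)$ for $\tau\ge1$, and $0$ otherwise. So the full Fourier transform of $Ru$ is supported in the closed cone $|\eta+\tau|\le\tau/2$. By \cite[Lemma 8.4.17]{Ho1} all the covectors of $WF_a(Ru)$ lie in this cone. In particular the point
\[
\rho:\qquad x=y=0,\quad t=0,\quad \xi=0,\quad\eta=1,\quad\tau=1,
\]
which belongs to $S$, is not in $WF_a(Ru)$.

Suppose that $\rho\notin WF_a(u)$. By the FBI characterization of the analytic wave front set \cite{Sj82}, the integral
\[
I(\lambda)=\int e^{-i\lambda(y_1+t)-\lambda(|x|^2+|y|^2+t^2)/2}\,u\;dx\,dy\,dt
\]
is then $O(e^{-c_0\lambda})$ as $\lambda\to+\infty$, for some $c_0>0$. On the other hand, Parseval's formula gives
\[
I(\lambda)=(2\pi\lambda)^{-3/2}\int
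e^{-\lambda|x|^2/2-(|\eta-\lambda|^2+(\tau-\lambda)^2)/(2\lambda)}\,\hat u\;dx\,d\eta\,d\tau ,
\]
and the integrand is nonnegative. Keep only the part where $\lambda\le\tau\le\lambda+1$ and $(x,\eta/\tau)$ lies in the set of Lemma \ref{l:low}. For large $\lambda$ we have there $|x|\le2s$ and $|\eta-\lambda|\le1+1/s$, and the volume of this part is at least a fixed negative power of $\lambda$. Therefore
\[
I(\lambda)\ge c(s)\,\lambda^{-C}e^{-(2s^2+116s)\lambda}.
\]
Choosing $s$ with $2s^2+116s<c_0$ we reach a contradiction. Hence $\rho\in WF_a(u)\setminus WF_a(Ru)$. \qed

\section{Some related model operators}

For operators of higher order the fibres of the characteristic set need not be linear, and the cone $S$ can be the whole characteristic manifold. Recall that a Treves curve is a non-constant curve in the characteristic manifold whose velocity is $\sigma$-orthogonal to the tangent space of that manifold. The idea that such a curve rules out analytic hypoellipticity goes back to \cite{Tr78}.

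\begin{proposition}\label{p:4}
In $\R^2_y\times\R_t$ let
\[
L=(\Delta_y-\partial_t^2)^2+|y|^2\partial_t^4 .
\]
The principal symbol of $L$ vanishes exactly to second order on a three-dimensional manifold, which is foliated by Treves curves. The operator is hypoelliptic with loss of one derivative, and it is analytic hypoelliptic.
\end{proposition}

\begin{proof}
The symbol is $(\tau^2-|\eta|^2)^2+|y|^2\tau^4$. It vanishes exactly to second order on
\[
B=\{y=0,\ |\eta|=|\tau|\ne0\}.
\]
On $B$ we have $\sigma=d\tau\wedge dt$, so the circles on which $t$ and $\tau$ are constant are Treves curves. The subprincipal symbol is zero. The positive trace $\tr^+$ is strictly positive, because the brackets $\{|\eta|^2,y_j\}$, $j=1,2$, do not vanish together on $B$. Hence $L$ is hypoelliptic with loss of one derivative \cite{BGH}.

We have $L=\sum_{j=1}^3Q_j^*Q_j$, with
\[
Q_1=\Delta_y-\partial_t^2,\qquad Q_2=y_1\partial_t^2,\qquad Q_3=y_2\partial_t^2 .
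\]
The energy inequality for the wave operator gives $\|v\|\le C\|Q_1v\|$ for $v$ supported in a fixed bounded set, and $(H1)$ follows. The fields $V_1=\partial_t$ and $V_2=y\cdot\partial_y+t\partial_t$ satisfy $(H2)$. Finally $L$ is elliptic off $B$, and $\mu=(\tau,t\tau)$ on $B$, so $(H3)$ holds. Theorem \ref{t:3} completes the proof.
\end{proof}

\begin{remark}
In Theorem \ref{t:1} the circles of $S$ are Treves curves of the component $\Sigma_2$, but $\Char P$ is singular along them. We leave open whether an analytic hypoelliptic sum of squares of vector fields can have a \emph{smooth} characteristic variety containing a Treves curve. The results above suggest that a correct necessary condition should exempt the Hamilton leaves which are compact and contained in a fibre.
\end{remark}

\end{document}
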